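\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\E{\mathbb E}
\def\CC{\mathbb C}
\def\Z{\mathbb Z}
\def\cl{\mathcal}
\def\vp{\varepsilon}
\def\Tr{{\rm Tr}}

\title{Remote injectivity without the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pisier proved that a von Neumann algebra $M$ is QWEP and has the weak* positive approximation property if and only if its identity factors as
$$Id_M=vu:\ M\xrightarrow{\ u\ }B(H)\xrightarrow{\ v\ }M$$
with $u,v$ positive and $u$ normal. We show that normality can be dropped, but that without the positivity of $u$ even the approximation property is lost. We construct a II$_1$ factor $M$ whose predual fails the compact approximation property, although $Id_M=vu$ with $H=\ell_2$, $u$ a normal isometry and $v$ unital completely positive. The matricial norms of $u$ can be made to grow as slowly as we wish, which is best possible. This disproves Pisier's conjecture that remote injectivity implies the weak* metric approximation property.
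\end{abstract}

By the work of Connes, Choi--Effros and Effros--Lance, a factorization
\begin{equation}\label{fac}
Id_M:\ M\xrightarrow{\ u\ }B(H)\xrightarrow{\ v\ }M
\end{equation}
by completely positive maps exists exactly when the identity of the von Neumann algebra $M$ is a pointwise weak* limit of normal finite rank unital completely positive maps. In \cite{P} Pisier found that, for QWEP algebras, this link between factorization and approximation survives when the word ``completely'' is deleted, provided $u$ is normal. The class of ``seemingly injective'' algebras obtained in this way contains the free group factors, by \cite{CH}.

Two assumptions on $u$ enter his proof, normality and positivity, and both are questioned in \cite[\S9]{P}. Pisier asks whether the first is essential. For the second he conjectures, with some reservations, that if $u$ is only a normal isometry and $v$ a complete contraction, then the predual $M_*$ still has the metric approximation property. We settle both points. Normality is not needed. The conjecture is false, and $M_*$ may fail Grothendieck's approximation property altogether.

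Our example is the semicircular system, in Shlyakhtenko's sense \cite{Sh}, of a reversible Markov chain. Its predual fails the approximation property by a telescoping of traces, in the tradition of Enflo \cite{En} and of Szankowski's Banach lattice \cite{Sz}. (De Laat \cite{dL} has recently applied such a telescoping to $C^*_\lambda(SL_3(\Z))$.) The main work is to produce $u$. We compress the algebra to the Fock space of a finite quotient of the chain. This compression is completely positive, but it does not take its values in the von Neumann algebra of the finite chain. We show that on elements of bounded degree it is close in norm to a map that does. The small correction preserves contractivity up to a factor close to $1$, but need not preserve positivity.

\section{Main result}

We write AP for ``approximation property'', u.c.p.\ for ``unital completely positive'', and $\|u\|_k$ for $\|Id_{M_k}\otimes u\|$. The following notions come from \cite{P}.

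\begin{dfn}
A von Neumann algebra $M$ is \emph{seemingly injective} if \eqref{fac} holds with $u$ normal, unital and positive and $\|v\|_{cb}=1$. It is \emph{remotely injective} if \eqref{fac} holds with $u$ normal, $\|u\|=1$ and $\|v\|_{cb}=1$. It has the \emph{weak* PAP} if $Id_M$ is a pointwise weak* limit of normal unital positive maps of finite rank.
\end{dfn}

The main theorem of \cite{P} (Theorem 1.11 there) says that $M$ is seemingly injective if and only if it is QWEP and has the weak* PAP, and that it suffices for this to have \eqref{fac} with $u,v$ positive and $u$ normal. Our first statement removes the last condition.

\begin{thm}\label{A}
The following properties of a von Neumann algebra $M$ are equivalent:
\begin{itemize}
\item[\rm(i)] there is a factorization \eqref{fac} with $u$ and $v$ positive,
\item[\rm(ii)] $M$ is seemingly injective,
\item[\rm(iii)] $M$ is QWEP and has the weak* PAP.
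\end{itemize}
Similarly, $M$ is remotely injective as soon as \eqref{fac} holds with $\|u\|=\|v\|_{cb}=1$.
\end{thm}

Our main result shows that the positivity of $u$ cannot be traded for any bound on its matricial norms short of complete boundedness.

\begin{thm}\label{B}
There is a II$_1$ factor $M$ with separable predual such that:
\begin{itemize}
\item[\rm(i)] $M_*$ fails the compact AP, and a fortiori the AP.
\item[\rm(ii)] For every sequence $\lambda_k\ge1$ tending to infinity, there is a factorization \eqref{fac} with $H=\ell_2$, $v$ u.c.p., $u$ normal, and
$$\|u\|_k\le\lambda_k\qquad\forall k\ge1.$$
\end{itemize}
In particular (take $\lambda_1=1$) $M$ is remotely injective.
\end{thm}

\begin{rem}
This disproves Conjecture (i) of \cite[\S9]{P}. The statement is sharp in two ways. If $(\lambda_k)$ could be bounded, $M$ would be injective by a theorem of Haagerup (see \cite[Rem.~1.4]{P}). If $u$ could be positive, $M$ would have the weak* PAP by Theorem \ref{A}. In both cases $M_*$ would have the metric AP.
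\end{rem}

A QWEP algebra whose predual is separable and has the bounded AP is isomorphic to a complemented subspace of $B(\ell_2)$ \cite[\S1]{P}. The converse fails.

\begin{cor}
There is a II$_1$ factor that is isomorphic to $B(\ell_2)$ as a Banach space and whose predual fails the AP.
\end{cor}

\begin{proof}
The factor of Theorem \ref{B} is isometric to a complemented subspace of $B(\ell_2)$. By \cite[Prop.~1.18]{P}, a non-nuclear von Neumann algebra with this property is isomorphic to $B(\ell_2)$.
\end{proof}

Inner products are linear in the first variable. The letter $K$ denotes a numerical constant that may change from line to line.

\section{Approximation and lifting properties}

A Banach space has the AP (resp.\ the compact AP) if its identity is a limit of finite rank (resp.\ compact) operators, uniformly on compact sets.

We will use the following lifting theorem of Robertson and Smith \cite{RS}. The case $n=1$ is due to Vesterstr\o m (see \cite[\S2]{P}).

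\begin{thm}\label{RS}
Let $A/I$ be a quotient of a unital $C^*$-algebra, let $E\subset A/I$ be a finite dimensional operator system and let $n\ge1$. Then the inclusion of $E$ has a unital $n$-positive lifting $E\to A$.
\end{thm}

Recall that a unital $2k$-positive map $\iota$ on $E$ satisfies $\|\iota\|_k=1$. Using an Auerbach basis one also has $\|\iota\|_{cb}\le\dim E$.

Theorem \ref{A} rests on the next proposition. For positive maps into a matrix algebra it appears in \cite[Cor.~6.7]{Mi}. The passage to $B(H)$ is modelled on Arveson's proof of Voiculescu's theorem \cite{Ar}.

\begin{pro}\label{normal}
Let $M$ be a von Neumann algebra. Any positive (resp.\ contractive) map $u:M\to B(H)$ is the pointwise norm limit of a bounded net of normal positive (resp.\ normal contractive) maps.
\end{pro}

\begin{proof}
Assume first that $B(H)=M_k$. By local reflexivity, $B(M,M_k)$ is isometrically the bidual of the space of normal maps, so the contractive case is Goldstine's theorem.

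For the positive case, fix $0<\eta\le1/(2k)$ and a finite $\eta$-net $(\omega_i)$ in the state space of $M_k$. If $b=b^*$ and $\omega_i(b)\ge0$ for all $i$, then $b\ge-\eta\|b\|$. Hence $\Tr\, b\ge\|b\|/2$ and $b+2\eta\Tr(b)1\ge0$. Choose normal self-adjoint maps $\psi_\alpha\to u$ and normal positive forms $\theta_{i,\alpha}\to\omega_iu$, pointwise on $M$. Then $\omega_i\psi_\alpha-\theta_{i,\alpha}\to0$ weakly in $M_*$, and after taking convex combinations we may assume that this holds in norm. Put
$$\psi'_\alpha=\psi_\alpha+\sum\nolimits_i|\omega_i\psi_\alpha-\theta_{i,\alpha}|(\cdot)\,1 .$$
The forms $\omega_i\psi'_\alpha$ are positive, so the normal map $\psi'_\alpha+2\eta\Tr(\psi'_\alpha(\cdot))1$ is positive. It tends pointwise to $u+2\eta\Tr(u(\cdot))1$, and $\eta$ is arbitrarily small.

Now let $H$ be arbitrary. Let $S\subset M$ be a finite set containing $1$ and let $0<\vp<1$. Split $H$ into separable subspaces reducing $u(S)$ and use a quasi-central approximate unit on each of them \cite{Ar}. This gives finite rank operators $e_j\ge0$ such that $\sum e_j^2=1$ and
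$$\Big\|u(x)-\sum\nolimits_j e_ju(x)e_j\Big\|\le\vp\qquad\forall x\in S.$$
Let $p_j$ be the support of $e_j$. By the first part there is a normal positive (resp.\ contractive) map $u_j:M\to p_jB(H)p_j$ that is within $\vp$ of $p_ju(\cdot)p_j$ on $S$. The map $(b_j)\mapsto\sum e_jb_je_j$ is normal and u.c.p. Hence $u'=\sum e_ju_j(\cdot)e_j$ is normal, positive (resp.\ contractive), and within $2\vp$ of $u$ on $S$. In the positive case $\|u'\|=\|u'(1)\|\le\|u\|+2$.
\end{proof}

\section{Semicircular systems}\label{semi}

Let $P$ be a reversible Markov kernel on a standard probability space $(Z,\nu)$, and let $(z_0,z_1,\dots)$ be the stationary chain. Let $H_d$ be the space of square integrable functions of $(z_0,\dots,z_d)$. We set
$$\cl F=\bigoplus\nolimits_{d\ge0}H_d,\qquad\Omega=1\in H_0 .$$
A function $f\in L_\infty(Z)$ acts on $\cl F$ as multiplication by $f(z_0)$. Define an isometry $\ell$ by
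$$(\ell\zeta)(z_0,\dots,z_{d+1})=\zeta(z_1,\dots,z_{d+1})\qquad(\zeta\in H_d).$$
Then $\ell^*f\ell=Pf$. We denote by $\Phi(P)$ the von Neumann algebra generated by $L_\infty(Z)$ and $s=\ell+\ell^*$. This is the $L_\infty(Z)$-valued semicircular system with covariance $P$. By \cite{Sh} (see also \cite[\S3]{KV}), $\tau(x)=\langle x\Omega,\Omega\rangle$ is a faithful normal trace on it and $\cl F=L_2(\tau)$. The right action of $f\in L_\infty(Z)$ on $H_d$ is multiplication by $f(z_d)$.

Let $\cl A\subset L_\infty(Z)$ be a weak* dense unital $*$-subalgebra with $P\cl A\subset\cl A$. Let $\cl A_d\subset H_d$ be the span of the functions $\xi=f_0(z_0)\cdots f_d(z_d)$ with $f_i\in\cl A$. For such a $\xi$ and $0\le i\le d$, put
$$W_i(\xi)=f_0\,\ell\,f_1\cdots\ell\, f_i\,\ell^*f_{i+1}\cdots\ell^*f_d,\qquad W(\xi)=\sum\nolimits_{i=0}^dW_i(\xi).$$
Thus $W_i(\xi)$ vanishes on $H_n$ for $n<d-i$, and on the other $H_n$ it is given by
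\begin{multline}\label{wick}
(W_i(\xi)\zeta)(z_0,\dots,z_i,t)\\
=\int\xi(z_0,\dots,z_d)\,\zeta(z_d,\dots,z_i,t)\,P(z_i,dz_{i+1})\cdots P(z_{d-1},dz_d).
\end{multline}
Here $t$ stands for the remaining coordinates. This formula extends $W_i$ linearly to $\cl A_d$, and $W(\xi)\Omega=\xi$. The relation $\ell^*f\ell=Pf$ shows by induction that the operators $W(\xi)$ span the $*$-algebra $\cl P$ generated by $\cl A$ and $s$.

We allow $\xi$ to be $M_k$-valued, and we put $\|\xi\|_{(i)}=\|W_i(\xi)\|$. This is also the norm of $W_i(\xi)$ on $H_{d-i}$. Indeed, both are the essential supremum over $z_i$ of the norm of the integral operator with kernel $\xi$, from the variables after $z_i$ to the variables before $z_i$. In particular, for $\CC^k$-valued functions $F(z_0,\dots,z_i)$ and $F'(z_i,\dots,z_d)$ we have
\begin{equation}\label{test}
|\langle\xi,F\otimes F'\rangle|\le\|\xi\|_{(i)}\,\E\big[\E(|F|^2\mid z_i)^{1/2}\,\E(|F'|^2\mid z_i)^{1/2}\big].
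\end{equation}
Here $F\otimes F'$ is matrix valued, and matrices carry the Hilbert--Schmidt inner product. The right side is at most $\|\xi\|_{(i)}\|F\otimes F'\|_2$.

The next lemma is a standard operator valued form of Haagerup's estimates \cite{Ha} (compare \cite{RX}). We include the proof.

\begin{lem}\label{haag}
Let $x=\sum_dW(\xi_d)\in M_k\otimes\cl P$, where $\xi_d\in M_k\otimes\cl A_d$. Then $\|\xi_d\|_{(i)}\le2\|x\|$ for all $i\le d$. For $0<r<1$, the element $T_r(x)=\sum_dr^dW(\xi_d)$ satisfies $\|T_r(x)\|\le\|x\|$.
\end{lem}

\begin{proof}
Appending a step at the end of a path identifies $\cl F\otimes_{L_\infty(Z)}H_1$ with $\cl F\ominus H_0$. For $b$ commuting with the right action of $L_\infty(Z)$, let $S(b)$ be $b\otimes1$ on $\cl F\ominus H_0$ and $0$ on $H_0$. Then $S$ is a $*$-homomorphism. If $\xi$ has degree $d$, then $S(W_i(\xi))$ agrees with $W_i(\xi)$ on $H_n$ for $n>d-i$ and vanishes on the other $H_n$. So the block of $x-S(x)$ from $H_{d-i}$ to $H_i$ is the restriction of $W_i(\xi_d)$. This proves the first assertion.

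Let $\Delta_r$ be multiplication by $r^n$ on $H_n$. Then
$$T_r(x)=r^2\Delta_rx\Delta_r+(1-r^2)\sum\nolimits_{j\ge0}S^j(\Delta_rx\Delta_r).$$
Indeed, on $H_{d-i+n}$ the right side multiplies $W_i(\xi_d)$ by $r^{d+2n+2}+r^d(1-r^{2n+2})=r^d$. The right side is a u.c.p.\ function of $x$, which proves the second assertion.
\end{proof}

\section{The counterexample}\label{ex}

The chain is built from families of sets that are almost disjoint, and that nevertheless cover pairs of points evenly.

\begin{lem}\label{sets}
Let $q$ be a large enough prime, let $h=\lfloor q^{9/10}\rfloor$ and let $q'\le2q^{100}$. There are $q'$ subsets $S_c\subset\Z/q$, each with $h$ elements, such that
$$|\theta S_c\cap\theta'S_{c'}|\le6q^{4/5}<h$$
whenever $\theta,\theta'$ are affine bijections of $\Z/q$ and $(\theta,c)\ne(\theta',c')$.
\end{lem}

\begin{proof}
Put each point in each set $S'_c$ independently with probability $2q^{-1/10}$. An affine map other than the identity fixes at most one point, so $|\theta S'_c\cap\theta'S'_{c'}|$ has mean at most $4q^{4/5}+1$. It depends on at most $2q$ independent variables, and each of them changes it by at most $2$. By the bounded differences inequality it exceeds $6q^{4/5}$ with probability at most $\exp(-q^{3/5}/4)$. Likewise $|S'_c|<h$ with probability at most $\exp(-2q^{4/5})$. The number of these events is polynomial in $q$, so with positive probability none of them occurs. We then take any $S_c\subset S'_c$ of size $h$.
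\end{proof}

Fix primes $q_n$ with $q_0$ large and $q_n^{100}\le q_{n+1}\le2q_n^{100}$. We set
$$L_n=\Z/q_n,\qquad h_n=\lfloor q_n^{9/10}\rfloor,\qquad\kappa_n=q_n/h_n .$$
Let $\cl C_{n+1}$ be the family of the sets $\theta S_c\subset L_n$, with $c\in L_{n+1}$, given by Lemma \ref{sets}. We call $c$ the \emph{label} of $C=\theta S_c$ and denote it by $c(C)$. Each label is carried by the same number of sets. We also put $\cl C_0=L_0$, each point being its own label. Let
$$g_n(c,C)=\kappa_n1_{c\in C}\qquad(c\in L_n,\ C\in\cl C_{n+1}).$$
For fixed $C$, the mean of $g_n(\cdot,C)$ is $1$. The affine group is doubly transitive. Hence, if $C$ is uniform among the sets with any given label, we have
\begin{equation}\label{design}
\E g_n(c,C)=1,\qquad\E\,g_n(c,C)g_n(c',C)=G_n(c,c'):=\begin{cases}\kappa_n&\text{if }c=c',\\ \rho_n&\text{if }c\ne c',\end{cases}
\end{equation}
where $\rho_n=\frac{q_n(h_n-1)}{(q_n-1)h_n}$. Note that $1/2\le1-1/h_n\le\rho_n\le1$.

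Let $\mu$ be the probability on $\prod_{n\ge0}\cl C_n$ for which $(C_0,\dots,C_n)$ has density $\prod_{j<n}g_j(c(C_j),C_{j+1})$ with respect to the uniform measure. The identities above give the following description of $\mu$. The coordinates of a given parity are independent and uniform. Conditionally on them, the coordinates $C_n$ of the other parity are independent, with densities
\begin{equation}\label{cond}
g_{n-1}(c(C_{n-1}),C_n)\ g_n(c(C_n),C_{n+1}),
\end{equation}
the first factor being absent for $n=0$. In particular $c(C_n)$ is then uniform on the set $C_{n+1}$.

Let
$$Z_{\rm odd}=\cl C_1\times\cl C_3\times\cdots,\qquad Z_{\rm ev}=\cl C_0\times\cl C_2\times\cdots,\qquad Z=Z_{\rm odd}\sqcup Z_{\rm ev}.$$
We give each half its uniform measure, with total mass $1/2$. Let $P(z,\cdot)$ be the conditional law under $\mu$ of the coordinates of the other parity, given $z$. This kernel is reversible, and \textbf{our algebra is} $M=\Phi(P)$. We take for $\cl A$ the functions of finitely many coordinates. It is stable under $P$ by \eqref{cond}.

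\begin{pro}\label{noAP}
The predual $M_*$ fails the compact AP.
\end{pro}

\begin{proof}
A function $f$ of finitely many $C_n$ defines an element of $\cl A_1$, equal to $f$ on $Z_{\rm odd}\times Z_{\rm ev}$ and to $0$ elsewhere. Put $\varphi_f(x)=2\langle x\Omega,f\rangle$. We have
\begin{equation}\label{norm1}
\|W(f)\|\le\|\E_\mu(|f|^2\mid{\rm odd})\|_\infty^{1/2}+\|\E_\mu(|f|^2\mid{\rm even})\|_\infty^{1/2}.
\end{equation}
If $|f|\le1_B$, where $B$ depends on coordinates of one parity only, then \eqref{test}, Lemma \ref{haag} and Kaplansky's theorem give $\|\varphi_f\|\le2\mu(B)$. Consider
$$t_n=\sum\nolimits_IW(1_I)\otimes\varphi_{1_I}\in M\otimes M_*,$$
where $I$ runs over the atoms of $\sigma(C_0,\dots,C_n)$. We claim that $(t_n)$ converges in the projective tensor product.

Let $n\ge1$. Let $B$ run over the atoms of the $\sigma$-algebra generated by $C_{n+1},C_{n-1},C_{n-3},\dots$, and let $B_j$ be the value of $C_j$ on $B$. The atoms at level $n+1$ are the non-null sets $I\cap B$. Therefore
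$$t_n-t_{n+1}=\sum_B\ \sum_{I:\ \mu(I\cap B)>0}W(1_{I\setminus B})\otimes\varphi_{1_{I\cap B}} .$$
The inner sum is the average, over independent signs $\vp_I$, of $W(f)\otimes\varphi_{f'}$, where $f=\sum\vp_I1_{I\setminus B}$ and $f'=\sum\vp_I1_{I\cap B}$. We have $|f'|\le1_B$, while $|f|$ is at most the indicator of the event
$$\{C_{n-1}=B_{n-1},\quad c(C_n)\in B_{n+1},\quad C_{n+1}\ne B_{n+1}\}.$$
Given the coordinates of the parity of $n+1$, this event has probability at most $6q_n^{4/5}/h_n$, by Lemma \ref{sets}. Given the other coordinates, it has probability at most $1/h_{n-1}$. By \eqref{norm1},
$$\|t_n-t_{n+1}\|_\wedge\le2\big((6q_n^{4/5}/h_n)^{1/2}+h_{n-1}^{-1/2}\big).$$
This is summable, which proves the claim.

Write $\lim t_n=\sum x_j\otimes\varphi_j$ with $\sum\|x_j\|<\infty$ and $\|\varphi_j\|\to0$. For bounded $T:M\to M$, put
$$\beta(T)=\sum\nolimits_j\varphi_j(Tx_j)=\lim_n\sum\nolimits_I\varphi_{1_I}(TW(1_I)).$$
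Then $\beta(Id_M)=1$. On the other hand, the last sum is the average of $2\langle T(W(f))\Omega,f\rangle$ over the functions $f=\sum_I\vp_I1_I$, and $\|W(f)\|\le2$. For a fixed $\zeta\in\cl F$, the average of $|\langle\zeta,f\rangle|^2$ is at most $\|\zeta\|^2\max_I\mu(I)\le\|\zeta\|^2/q_n$. It follows that $\beta(T)=0$ whenever $T$ maps the unit ball of $M$ into a compact subset of $L_2(\tau)$.

So the form $U\mapsto\beta(U^*)$ on $B(M_*)$ vanishes on the compact operators and equals $1$ at the identity. It is continuous for the topology of uniform convergence on the relatively compact set $\{\varphi_j\}$. This proves the proposition.
\end{proof}

\section{Finite models}\label{fin}

Fix an even integer $m\ge2$ and write $q,h,\kappa,\rho$ for $q_m,h_m,\kappa_m,\rho_m$. Let
$$\cl O=\cl C_1\times\cl C_3\times\dots\times\cl C_{m-1},\qquad\cl E=\cl C_0\times\cl C_2\times\dots\times\cl C_m,$$
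and let $\pi:Z\to\cl O\sqcup\cl E$ forget the coordinates beyond $m$. Let $Q$ be the reversible kernel on $\cl O\sqcup\cl E$ whose first step has the law of $(\pi z_0,\pi z_1)$. We put $N_m=\Phi(Q)$ and denote its Fock space by $\cl F'=\bigoplus H'_d$. Each $H'_d$ is finite dimensional.

For a sequence $\gamma=(\gamma_0,\dots,\gamma_d)$, let $Q[\gamma]$ be its probability for the stationary $Q$-chain, and let $P[\gamma]$ be the probability that $\pi z_i=\gamma_i$ for all $i$. We call $\gamma$ a \emph{word} if $Q[\gamma]>0$. For $w\in\cl E$, let $c(w)\in L_m$ be the label of its last coordinate. We put
$$G(w,w')=G_m(c(w),c(w')),\qquad g_w(z)=g_m(c(w),C_{m+1}(z))\quad(z\in Z_{\rm odd}).$$
For $o\in\cl O$ and $c\in L_m$ we have
\begin{equation}\label{weights}
Q[o]=\frac1{2|\cl O|},\qquad\sum_{c(w)=c}Q[w]=\frac1{2q}.
\end{equation}
Moreover, on $\pi^{-1}(o)$ the function $g_w$ has mean $1$ and $g_wg_{w'}$ has mean $G(w,w')$.

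The process $(\pi z_i)$ is not a Markov chain, but it has the Markov property at its visits to $\cl E$.

\begin{lem}\label{markov}
Let $z\in Z$ and let $(\pi z,b_1,\dots,b_j)$ be a word, $j\ge1$. The probability that the $P$-chain started at $z$ projects onto this word is
$$p(b)\quad\text{if }z\in Z_{\rm ev},\qquad\qquad p(b)\,g_{b_1}(z)\quad\text{if }z\in Z_{\rm odd},$$
where $p(b)$ depends on $z$ only through $\pi z$. For every word $\gamma$,
\begin{equation}\label{PQ}
P[\gamma]=Q[\gamma]\prod_{0<i<d,\ \gamma_i\in\cl O}G(\gamma_{i-1},\gamma_{i+1}).
\end{equation}
\end{lem}

\begin{proof}
If $\pi z=o\in\cl O$, then by \eqref{cond} $P(z,\pi^{-1}(w))$ is $g_w(z)$ times a function of $(o,w)$. Averaging over $C_{m+1}$ shows that this function is $Q(o,w)$.

Suppose that $\pi z=w\in\cl E$. Given $z_0=z$, the variables $\pi z_1$ and $C=C_{m+1}(z_1)$ are independent. The first has law $Q(w,\cdot)$. The second has density $g_m(c(w),C)\,g_{m+1}(c(C),C_{m+2}(z))$. We integrate first over the sets with a given label, using \eqref{design}, and then over the label. This gives
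$$\E\big(1_{\pi z_1=o}\,g_{w'}(z_1)\mid z_0=z\big)=Q(w,o)\,G(w,w').$$
The lemma follows from these formulae by induction on the length of the word.
\end{proof}

By \eqref{PQ}, the vectors
$$f_\gamma=Q[\gamma]^{-1/2}1_\gamma\in\cl F',\qquad e_\gamma=P[\gamma]^{-1/2}1_\gamma\in\cl F$$
are defined for every word. The $f_\gamma$ form an orthonormal basis and the $e_\gamma$ an orthonormal system. Let $J:\cl F'\to\cl F$ be the isometry $f_\gamma\mapsto e_\gamma$. Then $J\Omega=\Omega$. We set
$$\delta_m=\kappa^2\,|\cl O|\,q^{-1/2}.$$
Since $\kappa\le2q^{1/10}$ and $|\cl O|\le\prod_{j<m}q_j^3\le q_{m-1}^6\le q^{6/100}$, we have $\delta_m\to0$.

The next statement is the heart of the paper.

\begin{pro}\label{key}
For each $d\ge0$ there is a bounded operator $\Lambda_d:H_d\to H'_d\oplus H'_{d+2}$ such that, for all $k$ and all $\xi\in M_k\otimes\cl A_d$,
$$\|J^*W(\xi)J-W(\Lambda_d\xi)\|\le K(d+3)^2\,\delta_m\max_i\|\xi\|_{(i)} .$$
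\end{pro}

\begin{proof}
We assume $\max_i\|\xi\|_{(i)}\le1$. The matrices below have entries in $M_k$ and are tested on $\CC^k$-valued vectors.

\medskip\noindent\emph{Step 1: an inequality at the visits to $\cl E$.}
Let $w\in\cl E$. Let $F$ be a function of $(\pi z_0,\dots,\pi z_j)$ that vanishes unless $\pi z_j=w$, and let $F'$ be any function of $(z_j,\dots,z_d)$. By Lemma \ref{markov} and reversibility, $\E(|F|^2\mid z_j)$ is a constant multiple of $1_{\pi z_j=w}$. So \eqref{test} and Cauchy--Schwarz give
\begin{equation}\label{even}
|\langle\xi,F\otimes F'\rangle|\le Q[w]^{1/2}\,\|F\otimes F'\|_2 .
\end{equation}
This will be applied through the factorization
\begin{equation}\label{split}
e_{awb}=Q[w]^{1/2}\,e_{aw}(z_0,\dots,z_j)\,e_{wb}(z_j,\dots,z_d),
\end{equation}
which follows from \eqref{PQ}. Here $a$ has $j$ letters, and juxtaposition denotes concatenation.

\medskip\noindent\emph{Step 2: matrix entries.}
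Fix $0\le i\le d$. Consider a word $\gamma=a\gamma_ib$ and a possibly empty ``tail'' $t=(t_1,t_2,\dots)$ such that $\gamma_it$ is a word. To this pair we attach the matrix position with row $a\gamma_it$ and column $\bar b\gamma_it$, where $\bar b$ is $b$ reversed.

Let $\sigma\in M_k\otimes H'_d$. By \eqref{wick}, the entry of $W_i(\sigma)$ at this position is $Q[\gamma_i]^{-1/2}\langle\sigma,f_\gamma\rangle$, and all other entries vanish. In particular
\begin{equation}\label{finite}
\|\sigma\|_{(i)}=\max_{y\in\cl O\sqcup\cl E}Q[y]^{-1/2}\,\big\|\big(\langle\sigma,f_{ayb}\rangle\big)_{a,b}\big\|,
\end{equation}
where $a$ has $i$ letters.

The operator $J^*W_i(\xi)J$ is supported on the same positions. Its entry there is
$$\big(P[a\gamma_it]\,P[\bar b\gamma_it]\big)^{-1/2}\ \E\big[\xi\,1_\gamma\,P(t\mid z_i)\big],$$
where $P(t\mid z)$ is the probability that the chain started at $z$ follows $t$. We compute this with Lemma \ref{markov}.

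If $\gamma_i\in\cl E$, we get $Q[\gamma_i]^{-1/2}\langle\xi,e_\gamma\rangle$. This is the entry of $W_i(J^*\xi)$.

If $\gamma_i=o\in\cl O$, then $P(t\mid z)=p(t)g_{t_1}(z)$ and
\begin{gather*}
P[aot]=Q[o]\,p(\bar a)p(t)\,G(\gamma_{i-1},t_1),\qquad
P[\bar bot]=Q[o]\,p(b)p(t)\,G(\gamma_{i+1},t_1),\\
P[\gamma]=Q[o]\,p(\bar a)p(b)\,G(\gamma_{i-1},\gamma_{i+1}).
\end{gather*}
Here any factor $p$, $g$ or $G$ that involves a missing letter is $1$. The entry is thus $Q[o]^{-1/2}\langle\xi,\chi_{\gamma,t_1}e_\gamma\rangle$, where
$$\chi_{\gamma,w}=\eta_{\gamma,w}\,g_w(z_i),\qquad\eta_{\gamma,w}=\Big(\frac{G(\gamma_{i-1},\gamma_{i+1})}{G(\gamma_{i-1},w)\,G(\gamma_{i+1},w)}\Big)^{1/2}.$$

So $J^*W_i(\xi)J-W_i(J^*\xi)$ is the direct sum over $(o,t)$ of the matrices with entries
$$Q[o]^{-1/2}\,\langle\xi,(\chi_{\gamma,t_1}-1)e_\gamma\rangle,\qquad\gamma=aob .$$
We say that $\gamma$ is \emph{repeated} if $0<i<d$ and $c(\gamma_{i-1})=c(\gamma_{i+1})$. We write this operator as $D_1+D_2+D_3$, where
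\begin{itemize}
\item $D_1$ collects the entries with $\gamma$ repeated,
\item $D_2$ those with $\gamma$ not repeated and $t$ empty,
\item $D_3$ those with $\gamma$ not repeated and $t$ non-empty.
\end{itemize}

\medskip\noindent\emph{Step 3: $D_1$ and $D_2$ are small.}
Both vanish unless $0<i<d$. On the entries of $D_1$ we have $|\chi-1|\le2\kappa^{3/2}$. On those of $D_2$ we have $|\chi-1|=1-\rho^{1/2}\le\kappa/q$.

Fix $(o,t)$ and $w\in\cl E$, and keep only the rows $a$ that end with $w$. Then $\chi$, and the property of being repeated, do not depend on the row. Take unit vectors $(\alpha_a)$ and $(\beta_b)$. By \eqref{split}, the sum
$$\sum\alpha_a\otimes\beta_b\,(\chi-1)e_{aob},$$
taken over the entries of $D_1$ (or of $D_2$), has the form $F\otimes F'$ of Step 1 with $j=i-1$. Its norm is at most $\sup|\chi-1|$. By \eqref{even}, this group of rows has norm at most
$$Q[o]^{-1/2}\,Q[w]^{1/2}\,\sup|\chi-1| .$$
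When groups of rows are stacked, the square of the norm is at most the sum of the squares. For $D_2$ we stack over all $w$. The matrix of $D_1$ is block diagonal according to the label $c(w)$, so we need only stack the $w$ with a given label. By \eqref{weights},
$$\|D_1\|\le2\kappa^{3/2}(|\cl O|/q)^{1/2}\le K\delta_m,\qquad\|D_2\|\le(2|\cl O|)^{1/2}\kappa/q\le K\delta_m .$$

\medskip\noindent\emph{Step 4: $D_3$ is one term of a Wick product of degree $d+2$.}
The operator $D_3$ need not be small. We encode its dependence on $t_1$ by inserting a round trip from $o$ to $t_1$ in the word. Define $R_i:H'_{d+2}\to H_d$ by
$$R_if_{aowob}=\big(Q[w]/Q[o]\big)^{1/2}\,(\chi_{\gamma,w}-1)\,e_\gamma$$
when $a$ has $i$ letters, $o\in\cl O$ and $\gamma=aob$ is not repeated. We let $R_i$ vanish on the other basis vectors. Put $\sigma=R_i^*\xi$. The formula for the entries at the beginning of Step 2 shows that
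\begin{equation}\label{D3}
D_3=W_{i+1}(\sigma).
\end{equation}
We claim that
\begin{equation}\label{R}
\|R_i\|\le K\kappa^2(|\cl O|/q)^{1/2}.
\end{equation}

Distinct words $\gamma$ give functions with disjoint supports, so we may fix $\gamma$. Let $\sum_w|\alpha_w|^2=1$ and put $\alpha'_w=\alpha_wQ[w]^{1/2}$. We must bound
$$\sum\nolimits_w\alpha'_w(\chi_{\gamma,w}-1)=\sum\nolimits_w\alpha'_w(g_w-1)+\sum\nolimits_w\alpha'_w(\eta_{\gamma,w}-1)g_w$$
in $L_2$ of the law of $z_i$ given $\gamma$. By Lemma \ref{markov}, this law has density $g_{\gamma_{i-1}}g_{\gamma_{i+1}}/G(\gamma_{i-1},\gamma_{i+1})\le2\kappa^2$ with respect to the uniform probability on $\pi^{-1}(o)$.

In the first sum we group the terms by label. By \eqref{weights}, the squared moduli of the new coefficients add up to at most $1/q$. For the uniform probability, the Gram matrix of the functions $g_m(c,\cdot)-1$ is $(G_m(c,c')-1)$. It is dominated by $\kappa\,Id$, because $\rho\le1$. So the first sum has norm at most $(2\kappa^3/q)^{1/2}$.

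The second sum is pointwise at most $\kappa\,(\sum_wQ[w]\,|\eta_{\gamma,w}-1|^2)^{1/2}$. Recall that $\gamma$ is not repeated. If $c(w)$ is the label of $\gamma_{i-1}$ or of $\gamma_{i+1}$, then $\eta_{\gamma,w}=\kappa^{-1/2}$, and these $w$ have total mass at most $1/q$. Otherwise $\eta_{\gamma,w}\in\{1,\rho^{-1/2}\}$, so that $|\eta_{\gamma,w}-1|\le2\kappa/q$. Hence the second sum is at most $K\kappa^2q^{-1/2}$. This proves \eqref{R}.

\medskip\noindent\emph{Step 5: the other terms of $W(\sigma)$ are small.}
We show that
\begin{equation}\label{other}
\|\sigma\|_{(j)}\le(2|\cl O|)^{1/2}\,\|R_i\|\le K\delta_m\qquad(j\ne i+1).
\end{equation}
The construction is symmetric under reversal of words, so we may assume $j\le i$. We use \eqref{finite} and distinguish three cases.

Suppose that $i-j$ is odd. In the words supporting $\sigma$, the letter at position $j$ is then some $w\in\cl E$. Consider a unit vector
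$$\zeta=\sum\alpha_{a'}\otimes\beta_{b'}\,f_{a'wb'},$$
where $a'$ has $j$ letters. The letters $\gamma_{i-1},\dots$ that determine the coefficient in the definition of $R_i$, and whether $\gamma$ is repeated, all lie in $wb'$. So by \eqref{split}, $R_i\zeta$ has the form $F\otimes F'$ of Step 1. By \eqref{even},
$$|\langle\sigma,\zeta\rangle|=|\langle\xi,R_i\zeta\rangle|\le Q[w]^{1/2}\|R_i\| .$$
Hence $\|\sigma\|_{(j)}\le\|R_i\|$.

Suppose that $i-j$ is even and $j>0$. Fix the letter $o\in\cl O$ at position $j$, and group the rows of the matrix in \eqref{finite} according to their last letter $w$. The group of $w$ is a submatrix of the matrix attached to the letter $w$ at position $j-1$. By the previous case it has norm at most $Q[w]^{1/2}\|R_i\|$. Stacking the groups gives $\|\sigma\|_{(j)}\le(2|\cl O|)^{1/2}\|R_i\|$.

Suppose finally that $j=0$ and $i$ is even. The test vectors are $\alpha\otimes\zeta$, with $\alpha\in\CC^k$ and $\zeta\in\CC^k\otimes H'_{d+2}$ of norm one. By \eqref{test}, $|\langle\xi,\alpha\otimes R_i\zeta\rangle|\le\|R_i\|$. This gives \eqref{other} again.

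\medskip
To conclude, we set $\Lambda_d=J^*+\sum_{i=0}^dR_i^*$. By \eqref{D3}, the operator $J^*W(\xi)J-W(\Lambda_d\xi)$ is the sum over $i$ of the operators
$$D_1+D_2-\sum\nolimits_{j\ne i+1}W_j(R_i^*\xi).$$
By Steps 3 and 5, each of them has norm at most $K(d+3)\delta_m$.
\end{proof}

\section{Proof of main result}

\begin{proof}[Proof of Theorem \ref{A}]
The equivalence (ii) $\Leftrightarrow$ (iii) is Pisier's, and (ii) $\Rightarrow$ (i) is clear. Assume (i). Let $(u_\alpha)$ be a bounded net of normal positive maps tending pointwise in norm to $u$, as in Proposition \ref{normal}. Let $\cl U$ be an ultrafilter refining the net. Define
$$\tilde u(x)=(u_\alpha(x))\in\Big(\bigoplus\nolimits_\alpha B(H)\Big)_\infty,\qquad\tilde v((b_\alpha))=\text{weak*-}\lim\nolimits_{\cl U}v(b_\alpha).$$
Both maps are positive and $\tilde u$ is normal. Since $v$ is norm continuous, $\tilde v\tilde u=Id_M$. The direct sum is the range of a normal conditional expectation on $B(\oplus_\alpha H)$. So \cite[Th.~1.11]{P} gives (ii). The same argument with contractions proves the last assertion.
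\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $M=\Phi(P)$ be the algebra of \S\ref{ex}. It is finite, with separable predual, and (i) is Proposition \ref{noAP}.

\medskip\noindent\emph{$M$ is a factor.}
Let $x$ be central and write $x\Omega=\sum\xi_d$. Then $f(z_0)\xi_d=f(z_d)\xi_d$ for all $f\in\cl A$. The measures $P(z,\cdot)$ have no atoms, so $\xi_d=0$ for $d\ge1$. Thus $x\in L_\infty(Z)$, and $xs\Omega=sx\Omega$ gives $Px=x$.

By Lemma \ref{markov}, the self-adjoint operator $P^2$ on $L_2(Z_{\rm ev})$ preserves the functions of $\pi z$. Hence $\E(x\mid\pi)$ is invariant for the chain on $\cl E$ with transitions $\sum_oQ(w,o)Q(o,w')G(w,w')$. This chain is irreducible. To see it, note that any two points of $L_n$ lie in a set of $\cl C_{n+1}$ with any prescribed label. So two elements of $\cl E$ whose sets meet at each of the levels $2,4,\dots,m$ have a common neighbour in $\cl O$. For the same reason, any two elements of $\cl E$ meet a common third one at each of these levels. Thus $\E(x\mid\pi)$ is constant on $Z_{\rm ev}$ for every $m$, and $x$ is a scalar. Since $M$ is infinite dimensional, it is of type II$_1$.

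\medskip\noindent\emph{Almost contractive maps into $N_m$.}
From now on $m$ runs over the even integers, and we write $J_m,\Lambda_{d,m}$ for the operators of \S\ref{fin}. Since $\delta_m\to0$, we can choose $r_m\to1$ and $d_m\to\infty$ so that
$$(d_m+3)^3\,\delta_m\to0,\qquad\sum\nolimits_{d>d_m}(d+1)\,r_m^d\to0 .$$
For $x\in M$ with $x\Omega=\sum\xi_d$, we put
$$u_m(x)=\sum\nolimits_{d\le d_m}r_m^d\,W(\Lambda_{d,m}\xi_d)\in N_m .$$
This map is normal and has finite rank. By Proposition \ref{key} and Lemma \ref{haag}, there are $\vp_m\to0$ such that
$$\|u_m(x)-J_m^*T_{r_m}(x)J_m\|\le\vp_m\|x\|\qquad\forall k\ \ \forall x\in M_k\otimes\cl P .$$
By Kaplansky's theorem it follows that
\begin{equation}\label{um}
\|u_m\|_{cb}\le1+\vp_m,\qquad\|u_m(x)\Omega-J_m^*\Delta_{r_m}x\Omega\|\le\vp_m\|x\|\quad\forall x\in M.
\end{equation}

\medskip\noindent\emph{Passage to the ultraproduct.}
Let $p$ be a noncommutative polynomial in $s$ and finitely many elements of $\cl A$. For large $m$ the same expression defines an element $p_m\in N_m$, and the norms $\|p_m\|$ are bounded. Applying $P$ raises the largest index of the coordinates involved by at most one. Moreover $P$ and $Q$ agree on the functions of the coordinates of index less than $m$. So for large $m$, the vectors $p_m\Omega$ and $p\Omega$ are given by the same bounded functions on paths. In particular $p_m$ and $p$ have the same trace.

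By \eqref{PQ}, $J_m$ multiplies a function of degree $d$ by at most $d$ factors $G^{-1/2}$. Each of them is at most $\sqrt2$, and is equal to $\rho_m^{-1/2}$ outside a set of probability at most $\kappa_m/q_m$. Since $\rho_m\to1$ and $\kappa_m/q_m\to0$, we obtain
\begin{equation}\label{Jp}
J_mp_m\Omega\to p\Omega .
\end{equation}

Let $\cl U$ be a free ultrafilter. The map $p\mapsto(p_m)$ extends to a trace preserving embedding of $M$ into the tracial ultraproduct $\prod N_m/\cl U$. Let $\Psi:(\bigoplus N_m)_\infty\to M$ be the quotient map followed by the conditional expectation onto $M$. It is u.c.p. By \eqref{um} and \eqref{Jp}, for every $x\in M$ and every $p$ we have
$$\tau\big(p^*\,\Psi((u_m(x))_m)\big)=\lim_{\cl U}\langle u_m(x)\Omega,p_m\Omega\rangle=\lim_{\cl U}\langle\Delta_{r_m}x\Omega,J_mp_m\Omega\rangle=\tau(p^*x).$$
Hence
\begin{equation}\label{id}
\Psi((u_m(x))_m)=x\qquad\forall x\in M.
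\end{equation}

\medskip\noindent\emph{Lifting to matrices.}
Consider the tracial free product of $\ell_\infty(\cl O\sqcup\cl E)$, with minimal projections $p_y$ of trace $Q[y]$, and of the algebra generated by a standard semicircular element $s'$. The element
$$\sum\nolimits_{y,y'}\big(Q(y,y')/Q[y']\big)^{1/2}\,p_y\,s'\,p_{y'}$$
is semicircular over $\ell_\infty(\cl O\sqcup\cl E)$ with covariance $Q$. So $N_m$ embeds in this free product with its trace. By Voiculescu's asymptotic freeness theorem \cite{Vo}, it therefore embeds in a tracial ultraproduct of matrix algebras. The latter is a quotient of $\mathbb B=(\bigoplus_nM_n)_\infty$. Let $\psi_m:\mathbb B\to N_m$ be the quotient map followed by the conditional expectation.

Let $E_m\subset N_m$ be a finite dimensional operator system containing $u_m(M)$. Choose $k_m\ge1$ so that $\lambda_k\ge\dim E_m$ for all $k>k_m$. By Theorem \ref{RS} there is a unital $2k_m$-positive map $\iota_m:E_m\to\mathbb B$ such that $\psi_m\iota_m$ is the identity of $E_m$. Then $\|\iota_m\|_k=1$ for $k\le k_m$, and $\|\iota_m\|_k\le\dim E_m\le\lambda_k$ for $k>k_m$. We define
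$$u(x)=\big((1+\vp_m)^{-1}\iota_mu_m(x)\big)_m\in\Big(\bigoplus\nolimits_m\mathbb B\Big)_\infty\subset B(\ell_2),$$
where the inclusion is block diagonal. This map is normal, and $\|u\|_k\le\lambda_k$ for all $k$ by \eqref{um}. Let $v$ be the block diagonal compression followed by the map $(b_m)\mapsto\Psi((\psi_m(b_m))_m)$. Then $v$ is u.c.p. Since $\vp_m\to0$, \eqref{id} gives $vu=Id_M$. This proves (ii).
\end{proof}

\begin{rem}
The factor $M$ also fails the Haagerup property. If a bounded net $(T_\alpha)$ tends pointwise weak* to $Id_M$, then $\beta(T_\alpha)\to1$ by dominated convergence. But we saw in the proof of Proposition \ref{noAP} that $\beta$ vanishes on the maps that are compact on $L_2(\tau)$.
\end{rem}

\section{Some questions}

We have not been able to decide whether the weak* PAP implies QWEP, that is, whether QWEP can be omitted from (iii) in Theorem \ref{A}. This question from \cite{P} is left open.

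In \cite[\S9]{P} the conjecture disproved here was meant to show that $B(H)^{**}$ is not remotely injective, and thereby to produce an ideal of a separable $C^*$-algebra with no contractive lifting. Such an ideal has recently been constructed by other means in \cite{ZDT}. Theorem \ref{B} shows that the failure of the AP in the predual cannot by itself rule out remote injectivity. It would be interesting to have an intrinsic description of the remotely injective algebras. In particular, is $\Phi(P)$ remotely injective for every reversible kernel $P$?

\end{document}
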